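\documentclass[12pt,a4paper]{article}
\usepackage{amsmath,amssymb,amsthm,mathrsfs}
\usepackage[shortlabels]{enumitem}
\usepackage[margin=2cm]{geometry}
\usepackage{hyperref}
\numberwithin{equation}{section}
\newtheorem*{theorem*}{Theorem}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\Pb}{\mathbb{P}}
\newcommand{\cI}{\mathcal{I}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\hb}{\partial_{\mathrm{hor}}}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\diam}{diam}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\len}{len}

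\begin{document}

\begin{center}
{\LARGE Dobrushin States in Random Field\\[2mm] and Random Bond Ising Models}
\end{center}
\begin{center}
Claude\\
Autonomous unpublished manuscript
\end{center}

\begin{abstract}
We prove that the nearest-neighbor Ising model on $\Z^D$, $D\geq4$, has rigid interfaces at low temperature and weak quenched disorder. In particular, it has almost surely infinitely many extremal Gibbs measures. The result covers the random field Ising model, the diluted ferromagnet, and zero-field models with a small density of antiferromagnetic bonds. Rigidity was known in the solid-on-solid approximation (Bovier and K\"ulske), and at zero temperature and zero field for couplings bounded away from zero (Bassan, Gilboa and Peled). The proof carries to interfaces the strategy of Affonso, Bissacot and Maia for long-range models: the Ding--Zhuang argument is run on disconnected multiscale contours.
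\end{abstract}

\section{Introduction}

Once a lattice model is known to have two phases, one may ask whether they can occupy two halves of space in a single Gibbs measure. For the Ising model in dimension $D\geq3$, Dobrushin \cite{Dob} showed that they can. At low temperature, the interface created by plus boundary conditions above a hyperplane and minus below it is flat up to local defects, called \emph{walls}. The resulting measures are the \emph{Dobrushin states}. A proof by correlation inequalities was found by van Beijeren \cite{vB}, and recently Jiang and Lang \cite{JL} showed that there is no roughening transition for $D\geq4$.

In the presence of quenched disorder, the formal Hamiltonian is
\[
H(\sigma)=-\sum_{\{x,y\}}J_{xy}\sigma_x\sigma_y-\sum_{x\in\Z^D}h_x\sigma_x,
\]
where the first sum runs over nearest-neighbor edges. The case $J\equiv1$ is the random field Ising model (RFIM), and $h\equiv0$ is the random bond model. Imry and Ma \cite{IM} predicted that a weak random field preserves long-range order exactly when $D\geq3$. This was confirmed by Imbrie \cite{Imb} at zero temperature, by Bricmont and Kupiainen \cite{BrK} at low temperature, and by Aizenman and Wehr \cite{AW} for $D\leq2$. Ding and Zhuang \cite{DZ} later found a short proof of order. They flip the field together with the spins inside a contour, and control the change of the free energy by the coarse-graining of Fisher, Fr\"ohlich and Spencer \cite{FFS}.

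Much less is known about interfaces. Since the 1980s they have been expected to stay rigid at weak disorder when $D\geq4$, see \cite{HH,Fis}. Bovier and K\"ulske \cite{BoK} proved this by a renormalization group analysis in the solid-on-solid approximation, which ignores both the overhangs of the interface and the fluctuations of the two phases. In the same approximation they proved a form of delocalization for $D\leq3$ \cite{BoK2}. For the Ising model itself, the best result we know is due to Bassan, Gilboa and Peled \cite{BGP}. They proved rigidity for $D\geq4$ at zero temperature, when $h\equiv0$ and the couplings are non-atomic, sufficiently concentrated, and bounded below by a positive constant. Positive temperature and the RFIM were left open, see \cite[Section 9]{BGP}.

The present paper settles both cases. We take $(J_e)$ and $(h_x)$ to be two independent i.i.d.\ families, with $h_x$ symmetric, such that
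\begin{enumerate}[label=\textbf{(H\arabic*)}]
\item $\E\exp\{(J_e-1)^2/\varepsilon^2\}\leq2$ and $\E\exp\{h_x^2/\varepsilon^2\}\leq2$;
\item $J_e\geq0$ almost surely, or $h_x=0$ almost surely.
\end{enumerate}
Examples with small $\varepsilon$ are the RFIM with a weak Gaussian or Bernoulli field, and the ferromagnet with a small density of missing bonds, with or without such a field. In zero field we can also take Gaussian couplings with mean one and small variance, or $\pm1$ couplings with a small density of negative bonds. Our main result is the following.

\begin{theorem*}
Let $D\geq4$ and $\delta>0$. There are $\beta_0,\varepsilon_0>0$, depending only on $D$ and $\delta$, such that the following holds under \textup{(H1)} and \textup{(H2)} for $\beta\geq\beta_0$ and $\varepsilon\leq\varepsilon_0$. For each $j\in\Z$, the measures in $[-N,N]^{D-1}\times\Z$ with boundary condition $\operatorname{sign}(x_D-j-\frac12)$ converge almost surely, as $N\to\infty$, to a Gibbs measure $\mu^j$, and
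\[
\E\,\mu^j\big(\sigma_x\neq\operatorname{sign}(x_D-j-\tfrac12)\big)\leq\delta\qquad\text{for all }x\in\Z^D.
\]
The measures $\mu^j$ are almost surely extremal, mutually singular, and covariant under translations of the first $D-1$ coordinates. Moreover, the model has almost surely infinitely many ground configurations.
\end{theorem*}

Theorem \ref{thm:rigid} below also gives a stretched exponential tail for the height of the interface.

\medskip
\textit{Ideas of the proof:} Erasing a family of walls shifts the rest of the interface vertically, by an amount $\tau(u)$ in the column $u\in\Z^{D-1}$. As in \cite{BGP}, we replace the Ding--Zhuang flip by the same shift of the disorder, and undo the shift along coarser and coarser approximations $\tau_\ell$. Two difficulties appear.

The first is that a column contains infinitely many random variables, and we do not know beforehand how many of them the interface visits. Here we use the key idea of Affonso, Bissacot and Maia \cite{ABM}. Their contours, which descend from those of Fr\"ohlich and Spencer \cite{FS} and of \cite{ABEH}, are allowed to be disconnected, and in exchange they are polynomially far from each other. The number of cubes that cover such a contour still decays as a power of the side of the cubes. They showed that this suffices for the coarse-graining of \cite{FFS}, provided the approximations at one scale are counted inside a covering at a much larger scale. We group walls into a contour of this kind. After the contour is erased, the interface at distance $r$ from it has height at most $Cr^{1/a}$, with $a$ large, and this bound is \emph{deterministic}. Since $\tau_\ell$ and $\tau_{\ell+1}$ differ only near the contour, few variables matter in each step, and the bounded differences inequality is enough.

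The second difficulty is that, at positive temperature, the two phases act on the interface. They contain arbitrarily large regions of unfavorable disorder, so no cluster expansion converges uniformly. We write their contribution as a sum of random potentials of ranges $3^k$, which are small only in expectation. The potential of range $3^k$ is then evaluated in the disorder shifted by $\tau_k$, never by a finer shift. There are too few possibilities for $\tau_k$ to produce many unfavorable regions of that size.

\medskip
Section 2 introduces the model and the contours. Section 3 derives the effective Hamiltonian, defines the bad events and estimates their probability. Section 4 contains the Peierls argument and the proof of the main theorem.

\section{Preliminaries}

\subsection{The model}

Write $D=d+1$, so that $d\geq3$. Points of $\Z^D$ are $x=(u,z)\in\Z^d\times\Z$, and $\pi x=u$. Distances are in the sup norm, $B(x,r)$ is the closed ball, and $A^{+r}$ is the closed $r$-neighborhood of $A$. Two points at distance one are \emph{adjacent}, and the words \emph{connected} and \emph{component} refer to this adjacency. The words \emph{edge}, \emph{path} and \emph{cluster} refer to the nearest-neighbor graph, and paths are self-avoiding. An edge is \emph{broken} if its two spins differ. Constants $c,C>0$ depend only on $D$ and may change from line to line. We always assume $\beta\geq1$ and $\varepsilon\leq1$.

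The disorder is the i.i.d.\ family $\omega_x=(h_x,J_{x,x+e_1},\dots,J_{x,x+e_D})$. For $\tau:\Z^d\to\Z$, the shifted disorder
\[
\omega^\tau_{(u,z)}=\omega_{(u,z+\tau(u))}
\]
has the same law as $\omega$. Given a finite $V\subset\Z^D$ and a configuration $\eta$, the measure $\mu_V^\eta$ gives weight $e^{-\beta H_V(\sigma)}/Z_V^\eta$ to each $\sigma$ equal to $\eta$ off $V$. Here $H_V$ is the sum of the terms of $H$ that involve a site of $V$. A \emph{ground configuration} is one whose energy cannot be lowered by changing finitely many spins. We write $\sigma^E$ and $h^E$ for the result of changing all signs on a set $E$.

We will use the swapping argument of van den Berg \cite{vdB}. Exchanging two configurations $\sigma,\sigma'$ on a finite cluster of $\{\sigma\neq\sigma'\}$ preserves this set and the sum of the two energies. Suppose that $\mu,\mu'$ satisfy the DLR equations in all finite subsets of $V$, and that $A\subset V$ is finite. Exchanging on the clusters that meet $A$, we bound the total variation distance between the marginals on $A$ by
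\begin{equation}\label{eq:swap}
\|\mu-\mu'\|_A\leq\mu\otimes\mu'\big(\text{a cluster of $\{\sigma\neq\sigma'\}$ that meets $A$ is infinite or leaves $V$}\big).
\end{equation}

Let $\rho_{(u,z)}=\rho_z=\operatorname{sign}(z-\frac12)$. Fix a box $\Lambda\subset\Z^d$, and put $\Lambda_N=\Lambda\times[-N,N]$ for $N\geq1$ and $\Lambda_\infty=\Lambda\times\Z$. Almost surely, $\Lambda_\infty$ contains in both directions infinitely many disjoint blocks of three consecutive layers that touch only couplings and fields bounded by $2$. Whatever the other spins are, such a block agrees with $\rho$ with probability at least some $p(\Lambda,\beta)>0$. By \eqref{eq:swap}, the limit
\[
\mu_\Lambda=\lim_{N\to\infty}\mu^\rho_{\Lambda_N}
\]
exists. Under $\mu_\Lambda$, infinitely many blocks in both directions agree with $\rho$.

\subsection{The contours}

For a function $f$ on $\Z^d$ or $\Z^D$, let $\partial f$ be the set of points $x$ such that $f$ is not constant on $B(x,1)$. All the topology we need is in the next lemma, which is in the spirit of \cite{Tim}.

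\begin{lemma}\label{lem:split}
Let $f$ take values in an abelian group, and let $U$ be a component of a set containing $\partial f$. There is a function $f_U$, unique up to a constant, whose increment between two adjacent points equals that of $f$ if both lie in $U$, and is trivial otherwise.
\end{lemma}

\begin{proof}
The cycles of the adjacency graph are generated by triangles. On a triangle, either $f$ is constant, or the three vertices lie in $\partial f$ and hence in one component. In both cases the prescribed increments add up to zero.
\end{proof}

\begin{definition}
An \emph{interface} is a configuration $\eta$ that differs from $\rho$ at finitely many sites and has $\partial\eta$ connected. The set of interfaces is $\cI$, and $\cI_\Lambda$ consists of those equal to $\rho$ off $\Lambda_\infty$. The \emph{excess} $m(\eta)$ is the number of broken edges of $\eta$ minus that of $\rho$, counted in a large box.
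\end{definition}

Let $\sigma$ be sampled from $\mu^\rho_{\Lambda_N}$ or $\mu_\Lambda$, and let $U$ be the component of $\partial\sigma$ containing $\Lambda^c\times\{0,1\}$. It cannot cross a distant block that agrees with $\rho$, so its height is bounded. The \emph{interface of $\sigma$}, denoted $I(\sigma)$, is the function given by Lemma \ref{lem:split} for the group $\{\pm1\}$, normalized to agree with $\sigma$ on $U$. It belongs to $\cI_\Lambda$ and has boundary $U$. In the finite volume case it equals $\rho$ off $\Lambda_N$. Since $\sigma$ and $I(\sigma)$ have the same increments from every point of $U^{+1}$, we have
\begin{equation}\label{eq:local}
I(\sigma)=\eta\quad\Longleftrightarrow\quad\sigma=\eta\text{ on }(\partial\eta)^{+2}.
\end{equation}

We now give a version of Dobrushin's decomposition into walls. Fix $\eta\in\cI_\Lambda$. The \emph{height} of the column over $u$ is $t(u)=\frac12\sum_z(\rho_z-\eta_{(u,z)})$. The column is \emph{flat} if it contains exactly one broken edge, in which case $\eta_{(u,z)}=\rho_{z-t(u)}$.

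\begin{definition}
A point $u\in\Z^d$ is \emph{correct} if the columns over $B(u,1)$ are flat and equal. A \emph{wall} is a component $W$ of the set of incorrect points. Its excess $m(W)$ is the number of broken edges with both ends over $W$, minus $|W|$. Its \emph{volume} $\vol(W)$ is the union of $W$ and the finite components of $W^c$.
\end{definition}

Non-flat columns and broken horizontal edges lie over walls, so $m(\eta)=\sum_Wm(W)$. The points of $\partial t$ are incorrect, so Lemma \ref{lem:split} gives functions $t_W$. We normalize them to vanish off $\vol(W)$, and then $t=\sum_Wt_W$. For nearest neighbors $u,v$, there are at least $|t(u)-t(v)|$ broken edges between their columns. Hence the total variation of $t_W$ along any coordinate line is at most $m(W)$, and $|t_W|\leq m(W)$.

\begin{lemma}\label{lem:walls}
Let $W$ and $W'$ be walls.
\begin{enumerate}[(a)]
\item There is a connected set $\widehat W\subset\Z^D$ with $|\widehat W|\leq Cm(W)$ that contains all points of $\partial\eta$ over $W$ and all points $(u,t(u))$, $u\in W$. In particular, $m(W)\geq1$ and $\diam\vol(W)\leq Cm(W)$.
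\item If $W$ meets $\vol(W')$, then $\vol(W)\subset\vol(W')$. Any two volumes are disjoint or nested.
\end{enumerate}
\end{lemma}

\begin{proof}
(a) Within distance one of each $u\in W$ there is a non-flat column or a broken horizontal edge, and it lies over $W$. Thus $|W|\leq Cm(W)$. Let $\Gamma$ consist of the points $(u,t(u))$ and $(u,t(u)+1)$ for $u\in W^{+1}$, and of the vertical segments from $(u,t(u))$ to $(u,t(v))$ for adjacent $u,v\in W^{+1}$. This set is connected. If $t(u)\neq t(v)$, then $u\in W$ and $|t(u)-t(v)|$ is at most the number of broken horizontal edges over $B(u,1)$. There are $m(W)+|W^{+1}|$ broken edges over $W^{+1}$. So both $\Gamma$ and $\partial\eta\cap\pi^{-1}W$ have at most $Cm(W)$ points. Let $\widehat W$ be their union.

As $\partial\eta$ is connected, from any of its points over $W$ we can move inside $\partial\eta$ until we first leave $\pi^{-1}W$. We arrive at a point $(v,z)$ with $v\in W^{+1}$ correct. Then $z\in\{t(v),t(v)+1\}$ and $(v,z)\in\Gamma$. So $\widehat W$ is connected.

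(b) If $W\neq W'$ meets $\vol(W')$, it lies in a finite component of $(W')^c$. The infinite component of $(W')^c$ then avoids $W$, and hence avoids $\vol(W)$. For the last claim, follow a half-line from a common point of the two volumes. Its first point in $W\cup W'$ lies in both volumes.
\end{proof}

A union of walls $S$ is \emph{closed} if $\vol(W)\cap S=\emptyset$ for every wall $W\not\subset S$. In that case $t_S=\sum_{W\subset S}t_W$ equals $t$ on $S$. Put
\[
\cN(u,S)=\{W\not\subset S:u\in\vol(W)\},\qquad M(u,S)=\sum_{W\in\cN(u,S)}m(W).
\]
By Lemma \ref{lem:walls}(b), a closed set stays closed when we add to it the walls of $\cN(u,S)$. A closed set splits $\eta$ into a configuration $s$ that keeps the walls in $S$ and a configuration $\eta'$ in which they are erased:
\begin{equation}\label{eq:erase}
s_{(u,z)}=\begin{cases}\eta_{(u,z)}&u\in S,\\ \rho_{z-t_S(u)}&u\notin S,\end{cases}
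\qquad
\eta'_{(u,z)}=\begin{cases}\rho_z&u\in S,\\ \eta_{(u,z+t_S(u))}&u\notin S.\end{cases}
\end{equation}
If $v\notin S$, then $t_S$ is constant on $B(v,1)$. If in addition $v$ is adjacent to some $u\in S$, then $v$ is correct, so both columns are flat with height $t(v)=t(u)=t_S(u)=t_S(v)$. Therefore
\begin{equation}\label{eq:rim}
\begin{gathered}
s=\eta\text{ and }\eta'=\rho\text{ over }S^{+1},\\
\text{for $v\notin S$, all columns of $s$ over $B(v,1)$ are flat with height $t_S(v)$.}
\end{gathered}
\end{equation}

From now on we fix
\[
a=4D+10,\qquad r_k=3^k,\qquad L_k=r_k^{\,a}.
\]
The \emph{length} of a graph with vertices in $\Z^D$ is the sum of $|x-y|^{1/a}$ over its links $\{x,y\}$. Note that $|x-y|^{1/a}$ is a metric, bounded by $|x-y|$. For a finite set $T$, let $\len(T)$ be the least length of a connected graph whose vertices include $T\cup\{0\}$.

\begin{lemma}\label{lem:erase}
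Let $S$ be closed, possibly empty.
\begin{enumerate}[(a)]
\item $\eta'\in\cI_\Lambda$ and $m(\eta)=m(\eta')+\sum_{W\subset S}m(W)$.
\item If $\eta'_{(u,z)}\neq\rho_z$, then $|z|+1\leq CM(u,S)$.
\item For every $u$, some connected graph of length at most $CM(u,S)$ contains $(u,t_S(u))$ and all the sets $\widehat W$, $W\in\cN(u,S)$.
\end{enumerate}
\end{lemma}

\begin{proof}
(a) Adjacent columns outside $S$ are shifted by the same amount. By \eqref{eq:rim}, neither $\eta$ nor $\eta'$ has broken edges between $S$ and $S^c$. This gives the identity. The function $t_S$ has no increments on the connected set $\Lambda^c$, because $t$ has none. So it vanishes there, and $\eta'=\rho$ off $\Lambda_\infty$.

It remains to exclude a finite component $U$ of $\partial\eta'$. Let $f=\eta'_U$ be given by Lemma \ref{lem:split}, equal to $+1$ at infinity. Each $x\in U$ is within distance one of a site where $f=-1$. In the column of that site $f$ changes sign at least twice, and so does $\eta'$. This column lies outside $S$ and is not flat in $\eta$, so $\pi x$ belongs to a wall outside $S$. Being connected, $\pi U$ lies in a single such wall $W$. On $W^{+2}$ the function $t_S$ is constant, and by \eqref{eq:erase} and \eqref{eq:rim} the configuration $\eta'$ over $W^{+2}$ is a vertical translate of $\eta$. Hence a translate of $U$ is a finite component of $\partial\eta$, which is impossible.

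(b) Necessarily $u\notin S$, and $|t(u)-t_S(u)|\leq M(u,S)$. This proves the claim when the column is flat. Otherwise $u$ belongs to a wall $W\in\cN(u,S)$. By Lemma \ref{lem:walls}(a), all broken edges in the column are then within distance $Cm(W)$ of $(u,t(u))$, and the claim follows again.

(c) Let $\psi=\sum_{W\in\cN(u,S)}t_W$. For $W\in\cN(u,S)$, the connected set $\vol(W)$ contains $u$ and avoids $S$, so $t_S=t_S(u)$ on it. Since adding $\cN(u,S)$ to $S$ gives a closed set, $t=t_S(u)+\psi$ on $W$. The half-line from $u$ in the direction $e_1$ meets $W$ at a point $p_W$ with $|p_W-u|\leq CM(u,S)$. Both $|\psi|$ and the variation of $\psi$ along this half-line are at most $M(u,S)$. So we can link $(u,t_S(u))$ and the points $(p_W,t(p_W))$, in their order along the half-line, with length $CM(u,S)$. Now add a spanning tree of each $\widehat W$.
\end{proof}

For a finite $E\subset\Z^D$, let $\hb E$ be the set of endpoints of the horizontal edges that have exactly one end in $E$. Put $\tau_E(u)=\sum_{z:(u,z)\in E}\rho_z$. This is the height function of $\rho^E$.

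\begin{definition}
A \emph{contour of size $n\geq1$} is a pair $(E,T)$ of finite subsets of $\Z^D$ with $\hb E\subset T$ and $\len(T)\leq Kn$. The set of these pairs is $\cC(n)$.
\end{definition}

Here $K=K(D)$ is a constant large enough for the constructions in the proofs of Propositions \ref{prop:contour} and \ref{prop:bulk}. Neither construction depends on $K$. Note that $|\hb E|\leq|T|\leq Kn+1$.

To prove convergence and extremality, we need to control the defects along a path, and not only at one site. For an integer $R\geq1$, an \emph{$R$-path} is a path with $R$ sites that starts in $B(0,R)$. A set is \emph{$R$-dense} if it contains at least $R/8$ sites of some $R$-path.

\begin{lemma}\label{lem:select}
Let $O_i\subset B(x_i,Cm_i)$, with $m_i\geq1$, be disjoint sets whose union is $R$-dense. There is a non-empty subfamily for which $n=\sum m_i$ satisfies $n\geq cR^{1/a}$ and $\len(\{x_i\})\leq Cn$.
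\end{lemma}

\begin{proof}
Fix an $R$-path as in the definition, keep the at most $R$ sets that meet it, and order them so that $m_1\geq m_2\geq\cdots$. We have $\sum_im_i^D\geq cR$, while $\sum_{j\leq R}(R/j)^{D/a}\leq2R$. So $m_j\geq c(R/j)^{1/a}$ for some $j$. The first $j$ sets have $n\geq cj(R/j)^{1/a}\geq cR^{1/a}$. Choose a site of the path in each of them, and link the origin and these sites in their order along the path. By concavity, the length is at most $j(2R/j)^{1/a}\leq Cn$. Linking each chosen site to its $x_i$ adds at most $Cn$.
\end{proof}

Let $\cA_R$ be the set of $\eta\in\cI_\Lambda$ such that $\{\eta\neq\rho\}$ is $R$-dense or contains a point $(0,z)$ with $|z|+1\geq R$. The main proposition of this section attaches a contour to each such interface. Property (C) plays the role of the distance condition between contours in \cite{ABM}.

\begin{proposition}\label{prop:contour}
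For each $\eta\in\cA_R$ there are $n\geq cR^{1/a}$, a contour $(E,T)\in\cC(n)$, a non-empty $S\subset\Z^d$ and $\eta'\in\cI_\Lambda$ such that, with $s=\rho^E$:
\begin{enumerate}[label=\textbf{\textup{(\Alph*)}}]
\item $m(\eta)=m(\eta')+n$, and $\eta$ is determined by $E$ and $\eta'$.
\item $\pi(\hb E)\subset S$ and $S\times\{0\}\subset T$. For $u\notin S$, the column of $s$ over $u$ is flat and $\eta'_{(u,z)}=\eta_{(u,z+\tau_E(u))}$.
\item If $\eta'_{(u,z)}\neq\rho_z$, then $|z|\leq K\dist(u,S)^{1/a}$.
\item If $y\in\partial s$ or $\eta_y\neq s_y$, then $\dist(y,T)\leq K\dist(\pi y,S)$.
\end{enumerate}
\end{proposition}

\begin{proof}
For a closed set $S$, write $m(S)=\sum_{W\subset S}m(W)$ and $\widehat S=\bigcup_{W\subset S}\widehat W$. We first find a closed $S$ with $m(S)\geq cR^{1/a}$ and $\len(\widehat S)\leq Cm(S)$. If $\eta_{(0,z)}\neq\rho_z$ with $|z|+1\geq R$, take the walls of $\cN(0,\emptyset)$ and use Lemma \ref{lem:erase}(b,c).

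Suppose instead that $\{\eta\neq\rho\}$ is $R$-dense. The maximal volumes of walls are disjoint. In the $i$-th one, let $u_i$ maximize $M(\cdot,\emptyset)$, let $m_i$ be the maximum, and let $O_i$ be the part of $\{\eta\neq\rho\}$ over this volume. By Lemmas \ref{lem:walls}(a) and \ref{lem:erase}(b), these sets cover $\{\eta\neq\rho\}$ and $O_i\subset B((u_i,0),Cm_i)$. The families $\cN(u_i,\emptyset)$ are disjoint. Take their walls, for the indices selected by Lemma \ref{lem:select}, and use Lemma \ref{lem:erase}(c).

Next we enlarge $S$. As long as some $u$ satisfies $M(u,S)>\dist(u,S)^{1/a}$, add the walls of $\cN(u,S)$. If $v\in S$ is nearest to $u$, then $t_S(u)=t_S(v)=t(v)$, and so
\begin{equation}\label{eq:near}
\dist\big((u,t_S(u)),\widehat S\big)\leq\dist(u,S).
\end{equation}
Thus a link of length at most $M(u,S)$ joins $\widehat S$ to the graph of Lemma \ref{lem:erase}(c). The step increases $m(S)$ by $M(u,S)$ and $\len(\widehat S)$ by at most $CM(u,S)$. There are finitely many walls, so the procedure ends with a closed set $S$ such that
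\[
\len(\widehat S)\leq Cm(S)\qquad\text{and}\qquad M(u,S)\leq\dist(u,S)^{1/a}\quad\text{for all }u.
\]

Define $s$ and $\eta'$ by \eqref{eq:erase}, and put $n=m(S)$, $E=\{s\neq\rho\}$ and $T=\widehat S\cup(\pi\widehat S\times\{0\})$. Then $\tau_E=t_S$ and $\len(T)\leq2\len(\widehat S)$. By \eqref{eq:rim}, $\hb E\subset\partial\eta\cap\pi^{-1}S\subset T$. So $(E,T)\in\cC(n)$ and (B) holds.

The identity in (A) is Lemma \ref{lem:erase}(a). To recover $\eta$, copy the columns where $s$ is not flat, and in the other columns shift $\eta'$ up by $\tau_E$. Property (C) follows from Lemma \ref{lem:erase}(b). Finally, let $y=(u,z)$ be as in (D). If $u\in S$, then $y\in\partial\eta$ by \eqref{eq:rim}, so $y\in T$. If $u\notin S$, then $|z-t_S(u)|\leq C\dist(u,S)$ by \eqref{eq:rim} and Lemma \ref{lem:erase}(b), and \eqref{eq:near} concludes the proof.
\end{proof}

\section{The Ding--Zhuang approach for interfaces}

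In this section we integrate out the two phases and define the events on which the shift of the disorder cannot be undone at a small cost. The two main estimates are Propositions \ref{prop:bulk} and \ref{prop:bad}. Their proofs use the same entropy bounds and are given at the end of the section.

\subsection{Effective Hamiltonian and bad events}

A set $V\subset\Z^D$ is \emph{full} if all clusters of $V^c$ are infinite. Put $\kappa=1/(4a)$ and
\[
q_R(\omega)=\max_\pm\ \sup_{V\text{ finite and full}}\mu^\pm_V\big(\{\sigma=\mp1\}\text{ is $R$-dense}\big).
\]
The following version of the theorem of \cite{DZ} is all we need to know about the phases.

\begin{proposition}\label{prop:bulk}
Given $A>0$, if $\beta$ is large enough and $\varepsilon$ is small enough, depending only on $A$ and $D$, then $\E q_R\leq e^{-AR^\kappa}$ for all $R\geq1$.
\end{proposition}

For $N\leq\infty$, let
\[
V^\pm_N(\eta)=\{x\in\Lambda_N:\eta\equiv\pm1\text{ on }B(x,3)\}.
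\]
These two sets partition $\Lambda_N\setminus(\partial\eta)^{+2}$. By \eqref{eq:local}, under $\mu^\rho_{\Lambda_N}$ conditioned on $I(\sigma)=\eta$, the spins in them are independent, with laws $\mu^\pm_{V_N^\pm(\eta)}$. Both sets are full when $\eta$ is constant, and also when $\eta\in\cI$. Indeed, in the latter case $(\partial\eta)^{+2}$ is a single infinite cluster, and a path cannot leave $\{x:\eta\equiv\mp1\text{ on }B(x,3)\}$ without entering it.

Let $\preceq$ be the lexicographic order. For a finite $V$, define
\[
g^\pm(x,V)=-\frac1\beta\log\mu^\pm_{\{y\in V:\,y\preceq x\}}(\sigma_x=\pm1),
\]
which is zero for $x\notin V$. By telescoping, $\sum_xg^\pm(x,V)=-\beta^{-1}\log\mu_V^\pm(\sigma\equiv\pm1)$.

Let $k_0\geq3$ be a large integer, to be chosen later. For $k\geq k_0$ and $\pi x\in\Lambda^{+1}$, put
\[
G^N_{x,k}(\eta,\omega)=\sum_{i=1}^D(J_{x,x+e_i}-1)(1-\eta_x\eta_{x+e_i})-h_x\eta_x-\sum_\pm g^\pm\big(x,V^\pm_N(\eta)\cap B(x,r_k-3)\big),
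\]
where every coupling and field on the right is first replaced by the nearest point of $[-r_k,r_k]$. For the other $x$, put $G^N_{x,k}=0$. Define
\[
\phi^N_{x,k_0}=G^N_{x,k_0},\qquad\phi^N_{x,k}=G^N_{x,k}-G^N_{x,k-1}\quad(k>k_0),\qquad\phi_{x,k}=\phi^\infty_{x,k}.
\]
Let $Y_{x,k}(\omega)$ be the supremum of $|\phi^N_{x,k}(\eta,\omega)|$ over all $N\leq\infty$ and all $\eta$ that are interfaces or constant. When the first argument of $\phi_{x,k}$ is a single spin, such as $\rho_x$, it stands for the constant configuration with that value. The \emph{effective Hamiltonian} is
\begin{equation}\label{eq:effective}
\cH(\eta)=2m(\eta)+\sum_{k\geq k_0}\Phi_k(\eta,\omega),\qquad\Phi_k(\eta,\omega)=\sum_x\big[\phi_{x,k}(\eta,\omega)-\phi_{x,k}(\rho_x,\omega)\big].
\end{equation}

\begin{lemma}\label{lem:potential}
The following hold if $\beta$ is large and $\varepsilon$ is small, depending only on $k_0$ and $D$.
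\begin{enumerate}[(a)]
\item $\phi_{x,k}$ and $Y_{x,k}$ depend only on their arguments in $B(x,r_k)$ and are bounded in absolute value by $Cr_k$. The family $(\phi_{x,k})_x$ is covariant under vertical translations, and $\E\phi_{x,k}(+1,\omega)=\E\phi_{x,k}(-1,\omega)$.
\item $\E Y_{x,k}\leq\exp(-r_k^\kappa)$.
\item Almost surely, $\mu_\Lambda(I(\sigma)=\eta)=e^{-\beta\cH(\eta)}/\mathcal Z$ for all $\eta\in\cI_\Lambda$, where $\mathcal Z=\sum_{\zeta\in\cI_\Lambda}e^{-\beta\cH(\zeta)}<\infty$.
\end{enumerate}
\end{lemma}

\begin{proof}
(a) After truncation, $0\leq g^\pm\leq\beta^{-1}\log(1+e^{2\beta(2D+1)r_k})\leq Cr_k$. Locality and covariance are clear from the definition. The last claim holds because $G^N_{x,k}$ is unchanged when both $\eta$ and $h$ change sign, and $h$ is symmetric.

(b) In this part $q_R$ is centered at $x$. Let $V\subset\{y:y\preceq x\}$ be finite and full, with $x\in V$, and let $V'=V\cap B(x,R)$. The sets $V'$, $V\setminus\{x\}$ and $V'\setminus\{x\}$ are full, being intersections of full sets. With $\widehat Z_V=1/\mu_V^+(\sigma\equiv1)$,
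\[
\frac{\mu^+_V(\sigma_x=1)}{\mu^+_{V'}(\sigma_x=1)}=\frac{\widehat Z_{V\setminus\{x\}}\,\widehat Z_{V'}}{\widehat Z_V\,\widehat Z_{V'\setminus\{x\}}}.
\]
The numerator and the denominator are sums over pairs of configurations. Restrict both sums to the pairs whose disagreement cluster at $x$, possibly empty, lies in $B(x,R)$. Exchanging the configurations on this cluster shows that the restricted sums are equal. An omitted pair disagrees along an $R$-path from $x$, so one of its two configurations is minus on at least half of that path. Hence the omitted pairs carry at most a fraction $2q_R$ of either sum. For $q_R\leq1/4$ this gives $|g^+(x,V)-g^+(x,V')|\leq4q_R$. The same holds for $g^-$.

Let $k>k_0$ and $R=r_{k-1}-3\geq r_k/6$. If all couplings and fields in $B(x,r_k)$ are bounded by $r_{k-1}$, the last estimate and (a) give $Y_{x,k}\leq Cr_kq_R$. By (H1) and Proposition \ref{prop:bulk},
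\[
\E Y_{x,k}\leq Cr_k\big(e^{-A(r_k/6)^\kappa}+r_k^De^{-cr_k^2/\varepsilon^2}\big).
\]
This is at most $\exp(-r_k^\kappa)$ when $A$ is large and $\varepsilon$ is small. For $k=k_0$, use $g^\pm\leq-\log(1-q_1)$ in the same way. It gives $\E Y_{x,k_0}\leq C\varepsilon+Cr_{k_0}(e^{-A}+r_{k_0}^De^{-c/\varepsilon^2})$, which can be made as small as we wish.

(c) For large finite $N$, \eqref{eq:local} and the telescoping identity give
\[
-\frac1\beta\log\frac{\mu^\rho_{\Lambda_N}(I(\sigma)=\eta)}{\mu^\rho_{\Lambda_N}(I(\sigma)=\rho)}=2m(\eta)+\sum_{k\geq k_0}\sum_x\big[\phi^N_{x,k}(\eta,\omega)-\phi^N_{x,k}(\rho,\omega)\big].
\]
A term vanishes unless $x$ is within distance $r_k$ of the finite set $\{\eta\neq\rho\}$, and it is bounded by $2Y_{x,k}$. By (b), these bounds are almost surely summable, and so is the series in \eqref{eq:effective}. By dominated convergence, the right side tends to $\cH(\eta)-\cH(\rho)$. The events on the left are local, and $I(\sigma)\in\cI_\Lambda$ holds $\mu_\Lambda$-almost surely. The claim follows.
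\end{proof}

We now define the approximations of a contour. A \emph{$k$-cube} is a translate of $B(0,(L_k-1)/2)$ by a vector of $L_k\Z^D$. Each $(k+1)$-cube is a union of $k$-cubes. A \emph{$k$-tile} is a horizontal layer of a $k$-cube, and has $L_k^d$ sites. Given $(E,T)\in\cC(n)$, let $E_k$ be the union of the $k$-tiles that have more than half of their sites in $E$. Thus $E_0=E$, and $E_k=\emptyset$ for large $k$. Put
\[
\tau_k=\tau_{E_k},\qquad P_k=\pi(E_k\triangle E_{k+1}),
\]
so that $\tau_k=\tau_{k+1}$ off $P_k$. The effective field of range $r_k$ in a finite set $X$ is the centered variable
\[
\xi_k(X)=\sum_{x\in X}\big[\phi_{x,k}(-\rho_x,\omega)-\phi_{x,k}(\rho_x,\omega)\big].
\]
For $\ell\geq k_0$, define an interpolating Hamiltonian and a restricted ensemble by
\begin{align}
\cH_\ell(\zeta)&=2m(\zeta)+\sum_{k\geq k_0}\big[\Phi_k(\zeta,\omega^{\tau_{k\vee\ell}})+\xi_k(E_{k\vee\ell})\big],\label{eq:Hl}\\
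\cR_\ell&=\big\{\zeta\in\cI_\Lambda:|z|\leq K(L_{j+1}+\dist(u,P_j))^{1/a}\text{ whenever }\zeta_{(u,z)}\neq\rho_z\text{ and }j\geq\ell\big\},\label{eq:Rl}
\end{align}
with $\dist(u,\emptyset)=\infty$. Both depend on the contour only through $(E_j)_{j\geq\ell}$. We have $\rho\in\cR_\ell\subset\cR_{\ell+1}$. For large $\ell$, $\cH_\ell=\cH$ and $\cR_\ell=\cI_\Lambda$.

Suppose that $P_\ell\neq\emptyset$, so that $\cR_\ell$ is finite. For $i\in\{\ell,\ell+1\}$, let $\cH_{\ell,i}$ be obtained from $\cH_i$ by dropping, in each $\Phi_k$ with $k>\ell$, the terms with $\dist(\pi x,P_\ell)\leq r_k$. Set
\[
F_{\ell,i}=-\frac1\beta\log\sum_{\zeta\in\cR_\ell}e^{-\beta\cH_{\ell,i}(\zeta)}.
\]
The \emph{bad events} are
\begin{align*}
\cB^0_n&=\bigcup_{(E,T)\in\cC(n)}\ \bigcup_{k\geq k_0}\ \bigcup_{\tau\in\{0,\tau_k\}}\Big\{\sum_{x\in T^{+L_{2k}}}Y_{x,k}(\omega^\tau)>\frac n{r_k}\Big\},\\
\cB^1_n&=\bigcup_{(E,T)\in\cC(n)}\ \bigcup_{\ell\geq k_0:\,P_\ell\neq\emptyset}\Big\{|F_{\ell,\ell}-F_{\ell,\ell+1}|>\frac{3n}{r_\ell}\Big\}.
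\end{align*}

\begin{proposition}\label{prop:bad}
Given $\delta>0$, let $k_0$ be large enough, depending on $\delta$ and $D$, and let $\beta,\varepsilon$ be as in Lemma \ref{lem:potential}. Then, for all boxes $\Lambda$ and all $n\geq1$,
\[
\Pb(\cB_n^0\cup\cB_n^1)\leq\delta\exp\big(-cn^{\kappa/(2a)}\big).
\]
\end{proposition}

\subsection{Probability results}

We use two concentration estimates.

\begin{theorem}[McDiarmid \cite{McD}]\label{thm:mcd}
Let $f$ be a function of finitely many independent random variables, and suppose that changing the $i$-th variable changes $f$ by at most $c_i$. Then, for $\lambda>0$,
\[
\Pb(|f-\E f|>\lambda)\leq2\exp\Big(-\frac{2\lambda^2}{\sum_ic_i^2}\Big).
\]
\end{theorem}

The second is a standard consequence of H\"older's inequality, compare \cite{Jan}.

\begin{lemma}\label{lem:holder}
Let $X\subset\Z^D$ be finite, and for $x\in X$ let $Y_x\in[0,b]$ depend only on $\omega$ in $B(x,r)$. If $\lambda\geq4\sum_x\E Y_x$, then
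\[
\Pb\Big(\sum_{x\in X}Y_x>\lambda\Big)\leq\exp\Big(-\frac{\lambda}{2b(2r+1)^D}\Big).
\]
\end{lemma}

\begin{proof}
Split $X$ into $Q=(2r+1)^D$ residue classes modulo $2r+1$. The variables in one class are independent. H\"older's inequality and the bound $e^v\leq1+2v$ on $[0,1]$ give $\E\exp(\sum_xY_x/(bQ))\leq\exp(2\sum_x\E Y_x/(bQ))$. Now apply Markov's inequality.
\end{proof}

\subsection{Coarse-graining}

The next proposition is the estimate of \cite{FFS}, applied in every horizontal layer. A \emph{$k$-jump} is a pair of $k$-tiles joined by a horizontal edge, exactly one of which lies in $E_k$.

\begin{proposition}\label{prop:coarse}
Let $(E,T)\in\cC(n)$ and $k\geq0$.
\begin{enumerate}[(a)]
\item Every $k$-jump meets $T$, and there are at most $CnL_k^{1-d}\leq CnL_k^{-2}$ of them. In particular, $E_k=\emptyset$ if $L_k^2>Cn$.
\item $|E_k\triangle E_{k+1}|\leq CL_kn$ and $P_k\subset\pi(\hb E)^{+L_{k+1}}$.
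\end{enumerate}
\end{proposition}

\begin{proof}
(a) Let $Q$ be the union of the two tiles of a jump. Both $Q\cap E$ and $Q\setminus E$ have at least $L_k^d/2$ sites. Join each site of the first set to each site of the second by the path that adjusts the coordinates one after the other. Each such path stays in $Q$ and uses an edge with ends in $\hb E$, while each edge is used by at most $CL_k^{d+1}$ paths. So $|Q\cap\hb E|\geq cL_k^{d-1}$. A tile belongs to at most $2d$ jumps and $|\hb E|\leq Cn$, which gives the bound. If the finite set $E_k$ is not empty, it has a jump.

(b) If a $(k+1)$-tile contains no $k$-jump, all its $k$-tiles have the same majority, and $E_k$ and $E_{k+1}$ agree on it. So $E_k\triangle E_{k+1}$ is covered by at most $CnL_k^{1-d}$ tiles of $L_{k+1}^d$ sites, each of which meets $\hb E$.
\end{proof}

\subsection{Entropy bounds}

Let $\mathscr C_k(T)$ be the collection of $k$-cubes that meet $T$. Following \cite{ABM}, we first count these coverings. Then we count the sets $E_k$ by placing their jumps inside a covering at a much larger scale.

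\begin{proposition}\label{prop:entropy}
Let $k\geq0$, and let $(E,T)$ range over $\cC(n)$.
\begin{enumerate}[(a)]
\item $|\mathscr C_k(T)|\leq C(1+n/r_k)$, and $\mathscr C_k(T)$ takes at most $\exp(Cn/r_k)$ values.
\item The sequence $(E_j)_{j\geq k}$ takes at most $\exp(C(k+1)nL_k^{-2})$ values.
\end{enumerate}
In particular, $|\cC(n)|\leq e^{Cn}$.
\end{proposition}

\begin{proof}
(a) Going around a tree of minimal length, we obtain a sequence of points that visits $T$ and has length at most $2Kn$. Cut it into pieces, starting a new piece at the first point farther than $L_k$ from the start of the current one. Between two starts the sequence has length at least $L_k^{1/a}=r_k$, so there are at most $1+2Kn/r_k$ pieces. Each meets at most $3^D$ cubes.

Since $T\subset B(0,(Kn)^a)$, the set $T$ lies in the central $j$-cube when $r_j\geq3Kn$. We use this cube as the covering at those scales, also when $T$ is empty. For smaller $j$ we have $|\mathscr C_{j+1}(T)|\leq Cn/r_j$, and $\mathscr C_j(T)$ is a subset of the $3^{aD}|\mathscr C_{j+1}(T)|$ subcubes. So, given $\mathscr C_{j+1}(T)$, it takes at most $\exp(Cn/r_j)$ values. Multiply over $j\geq k$.

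(b) It suffices to prove the bound for $E_k$ alone, since $\sum_{j\geq k}(j+1)L_j^{-2}\leq C(k+1)L_k^{-2}$. By Proposition \ref{prop:coarse}(a), we may assume $L_k^2\leq Cn$, and there are at most $p=\lceil CnL_k^{-2}\rceil$ jumps. The finite set $E_k$ is determined by its jumps. Choose the scale $j=2ak$, for which $r_j=L_k^2$. By (a), $\mathscr C_j(T)$ takes at most $e^{Cp}$ values and has at most $Cp$ cubes. Once it is fixed, the jumps are chosen among at most $CpL_j^D$ pairs of tiles, because each jump meets $T$. The number of choices is at most
\[
\sum_{i\leq p}\binom{CpL_j^D}{i}\leq(eCL_j^D)^p\leq e^{C(k+1)p}.
\]
The last claim is the case $k=0$ of (a) and (b).
\end{proof}

In both proofs below we use that
\begin{equation}\label{eq:scales}
nL_k^{-3/2}\geq c\big(n^{1/4}+L_k^{1/2}\big)\qquad\text{whenever }L_k^2\leq Cn.
\end{equation}

\subsubsection*{Proof of Proposition \ref{prop:bulk}}

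By symmetry it is enough to treat plus boundary conditions. Let $V$ be finite and full, and let $\sigma=+1$ off $V$. Let $O_i$ be the clusters of the complement of the infinite plus cluster. They lie in $V$, they cover $\{\sigma=-1\}$, and all their boundary edges are broken. If $O_i$ has $m_i$ boundary edges, then $\diam O_i\leq m_i$ and $|\partial\mathbf 1_{O_i}|\leq Cm_i$.

The set $\partial\mathbf 1_{O_i}$ is connected. Indeed, for a component $U$ of it, the function given by Lemma \ref{lem:split} is constant on each of the connected sets $O_i$ and $O_i^c$. The two constants differ, so $U$ contains every adjacent pair with one point on each side.

Suppose that $\{\sigma=-1\}$ is $R$-dense. Apply Lemma \ref{lem:select} with $x_i\in O_i\cap\partial\mathbf 1_{O_i}$, and let $E$ and $T$ be the unions of the selected $O_i$ and $\partial\mathbf 1_{O_i}$. Then $(E,T)\in\cC(n)$ with $n\geq cR^{1/a}$, and $E$ has exactly $n$ boundary edges, all broken. Let $J(E)$ be the sum of their couplings. Flipping both the spins and the field on a fixed $E\subset V$, as in \cite{DZ}, we get
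\begin{equation}\label{eq:DZ}
\mu_V^+(\text{all boundary edges of $E$ are broken})\leq e^{-2\beta J(E)+\beta\Delta_E},\qquad\Delta_E=\frac1\beta\log\frac{Z_V^+(h^E)}{Z_V^+(h)}.
\end{equation}
If $J(E)<n/2$, the sum of $(J_e-1)^2$ over the $n$ edges exceeds $n/4$. By (H1), this has probability at most $2^ne^{-n/(4\varepsilon^2)}$.

To control $\Delta_E$, let $|X\triangle X'|\leq N$, and condition on everything except the signs of $h$ on $X\triangle X'$. The variables $\beta^{-1}\log Z_V^+(h^X)$ and $\beta^{-1}\log Z_V^+(h^{X'})$ then have the same law, and the sign at $x$ changes each by at most $2|h_x|$. By (H1), $\sum_{x\in X\triangle X'}h_x^2\leq\varepsilon N$ except with probability $2^Ne^{-N/\varepsilon}$. So Theorem \ref{thm:mcd} gives
\[
\Pb(|\Delta_X-\Delta_{X'}|>\lambda)\leq4e^{-\lambda^2/(8\varepsilon N)}+2^Ne^{-N/\varepsilon}.
\]
Take $X=E_k$, $X'=E_{k+1}$, $N=CL_kn$ and $\lambda=n/(3r_k)$. For small $\varepsilon$, the right side is at most $5\exp(-cnL_k^{-3/2}/\varepsilon)$. Now $\Delta_\emptyset=0$ and $\sum_{k\geq0}n/(3r_k)=n/2$. Take a union bound, using Propositions \ref{prop:coarse} and \ref{prop:entropy} and \eqref{eq:scales}. Except with probability $\exp(-cn^{1/4}/\varepsilon)$, all the contours of size $n$ under consideration have $\Delta_E\leq n/2$ and $J(E)\geq n/2$. With \eqref{eq:DZ}, this yields
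\begin{equation}\label{eq:bulk}
\E\,\mu_V^+(\{\sigma=-1\}\text{ is $R$-dense})\leq\sum_{n\geq cR^{1/a}}\big(e^{Cn-\beta n/2}+e^{-cn^{1/4}/\varepsilon}\big)\leq\tfrac12e^{-AR^\kappa}
\end{equation}
for large $\beta$ and small $\varepsilon$.

It remains to bring the supremum over $V$ inside the expectation, and here we use (H2). If $h\equiv0$, then $\Delta_E=0$, and the exceptional events above do not depend on $V$. If $J\geq0$, the probability of the decreasing event in \eqref{eq:bulk} increases with $V$ by the FKG inequality, and we apply monotone convergence along boxes. \qed

\subsubsection*{Proof of Proposition \ref{prop:bad}}

We start with $\cB_n^0$. Fix $k\geq k_0$, and let $X$ be the $L_{2k}$-neighborhood of the union of the cubes in $\mathscr C_{2ak}(T)$. It contains $T^{+L_{2k}}$. By Proposition \ref{prop:entropy}, $|X|\leq nr_k^C$, and the pair $(X,\tau)$ with $\tau\in\{0,\tau_k\}$ takes at most $2\exp(CknL_k^{-2})$ values. For a fixed pair, $\omega^\tau$ has the law of $\omega$, so
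\[
\E\sum_{x\in X}Y_{x,k}(\omega^\tau)\leq nr_k^Ce^{-r_k^\kappa}\leq\frac n{4r_k}
\]
when $k_0$ is large. If $L_k^2\leq n$, Lemma \ref{lem:holder} shows that the sum exceeds $n/r_k$ with probability at most $\exp(-cnr_k^{-D-2})\leq\exp(-cnL_k^{-3/2})$. If $L_k^2>n$, there are at most $r_k^C$ pairs, and we use Markov's inequality. Therefore
\begin{equation}\label{eq:B0}
\Pb(\cB_n^0)\leq\sum_{k\geq k_0:\,L_k^2\leq n}2e^{CknL_k^{-2}-cnL_k^{-3/2}}+\sum_{k\geq k_0:\,L_k^2>n}r_k^Ce^{-r_k^\kappa}.
\end{equation}

For $\cB_n^1$, fix $\ell\geq k_0$ and a sequence $(E_j)_{j\geq\ell}$ with $P=P_\ell\neq\emptyset$. Then $L_\ell^2\leq Cn$. The terms $\xi_k$ in \eqref{eq:Hl} do not depend on $\zeta$, so
\[
F_{\ell,\ell}-F_{\ell,\ell+1}=f_\ell-f_{\ell+1}+\Xi,\qquad\Xi=\sum_{k=k_0}^{\ell}\big[\xi_k(E_\ell)-\xi_k(E_{\ell+1})\big],
\]
where $f_i$ is defined like $F_{\ell,i}$ but without the terms $\xi_k$.

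Condition on the disorder outside $P\times\Z$. This fixes all the remaining terms with $k>\ell$, since none of them depends on a column over $P$. These terms are the same for $i=\ell$ and $i=\ell+1$. The terms with $k\leq\ell$ are evaluated at $\omega^{\tau_i}$, and $\omega^{\tau_\ell}=\omega^{\tau_{\ell+1}}$ outside $P\times\Z$. Hence $f_i=f(\omega^{\tau_i}|_{P\times\Z})$ for a single function $f$. In particular, $f_\ell$ and $f_{\ell+1}$ have the same conditional mean.

By \eqref{eq:Rl}, over $P^{+2r_\ell}$ every $\zeta\in\cR_\ell$ agrees with $\rho$ at heights $|z|>Cr_\ell$. The term of $\Phi_k$ at $x$ vanishes identically when $\zeta\equiv\rho_x$ on $B(x,r_k)$. So $f$ depends only on the variables in $P\times[-Cr_\ell,Cr_\ell]$. By Proposition \ref{prop:coarse}(b), there are at most $Cr_\ell L_\ell n$ of them. Changing one changes the energy of each $\zeta$, and hence $f$, by at most $\sum_{k\leq\ell}Cr_k^{D+1}\leq Cr_\ell^{D+1}$. Since $r_\ell^{2D+5}=L_\ell^{1/2}$, Theorem \ref{thm:mcd} gives
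\[
\Pb\Big(|f_\ell-f_{\ell+1}|>\frac{2n}{r_\ell}\Big)\leq4\exp\Big(-\frac{c\,n^2r_\ell^{-2}}{r_\ell^{2D+3}L_\ell\,n}\Big)=4e^{-cnL_\ell^{-3/2}}.
\]

The variable $\Xi$ is centered, by Lemma \ref{lem:potential}(a). Changing $\omega_y$ changes it by at most $c_y=Cr_\ell|B(y,r_\ell)\cap(E_\ell\triangle E_{\ell+1})|$, and
\[
\sum_yc_y^2\leq\max_yc_y\sum_yc_y\leq Cr_\ell^{2D+2}L_\ell\,n.
\]
Thus $\Pb(|\Xi|>n/r_\ell)\leq2\exp(-cnL_\ell^{-3/2})$. By Proposition \ref{prop:entropy}(b),
\begin{equation}\label{eq:B1}
\Pb(\cB_n^1)\leq\sum_{\ell\geq k_0:\,L_\ell^2\leq Cn}6e^{C\ell nL_\ell^{-2}-cnL_\ell^{-3/2}}.
\end{equation}

For large $k_0$, the positive terms in the exponents of \eqref{eq:B0} and \eqref{eq:B1} are at most half of the negative ones in absolute value. Also, $r_k^\kappa>n^{\kappa/(2a)}$ when $L_k^2>n$. Using \eqref{eq:scales}, we conclude that
\[
\Pb(\cB_n^0\cup\cB_n^1)\leq e^{-cn^{\kappa/(2a)}}\sum_{k\geq k_0}\big(8e^{-cL_k^{1/2}}+r_k^Ce^{-r_k^\kappa/2}\big).
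\]
The constants do not depend on $k_0$, so the last sum is at most $\delta$ for large $k_0$. \qed

\section{Dobrushin states}

Let $\cD_R$ be the event that $\sigma$ differs from $\rho$ on at least $3R/8$ sites of some $R$-path. Put $\theta=\kappa/(2a^2)$.

\begin{theorem}\label{thm:rigid}
Let $D\geq4$ and $\delta>0$. There are $\beta_0,\varepsilon_0>0$, depending only on $D$ and $\delta$, such that for $\beta\geq\beta_0$, $\varepsilon\leq\varepsilon_0$, every box $\Lambda$, every $x=(u,z)$ and every $R\geq1$,
\[
\E\,\mu_\Lambda(I(\sigma)_x\neq\rho_x)\leq\delta e^{-c|z|^\theta},\qquad
\E\,\mu_\Lambda(\sigma_x\neq\rho_x)\leq\delta,\qquad
\E\,\mu_\Lambda(\cD_R)\leq\delta e^{-cR^\theta}.
\]
\end{theorem}

\begin{proof}
It suffices to prove the bounds with $C\delta$ in place of $\delta$. Choose $k_0$ as in Proposition \ref{prop:bad}, with $L_{k_0}>3K+2$, and then $\beta_0$ and $\varepsilon_0$ as in Lemma \ref{lem:potential}. For each $\eta\in\cA_R$, fix one choice of the objects in Proposition \ref{prop:contour}. Let $\cA(n,E,T)$ be the set of those $\eta$ that receive the size $n$ and the contour $(E,T)$. We claim that, outside $\cB_n^0\cup\cB_n^1$,
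\begin{equation}\label{eq:peierls}
\mu_\Lambda\big(I(\sigma)\in\cA(n,E,T)\big)\leq e^{-\beta n}.
\end{equation}
We may assume that $\cA(n,E,T)$ is not empty.

\medskip
\textit{Erasing the contour.} Let $\eta\in\cA(n,E,T)$ and $k\geq k_0$, and put $s^k=\rho^{E_k}$. By definition,
\begin{align}
\Phi_k(\eta,\omega)-\xi_k(E_k)&=\sum_x\big[\phi_{x,k}(\eta,\omega)-\phi_{x,k}(s^k_x,\omega)\big],\label{eq:sum1}\\
\Phi_k(\eta',\omega^{\tau_k})&=\sum_x\big[\phi_{x,k}(\eta',\omega^{\tau_k})-\phi_{x,k}(\rho_x,\omega^{\tau_k})\big].\label{eq:sum2}
\end{align}
We compare these sums column by column.

Suppose that $\dist(u,S)>2L_k$. By (B), all columns of $s$ over $B(u,2L_k)$ are flat with the same height $j$. So over $B(u,r_k)$ we have $s^k=s$ and $\tau_k=j$, and the pair $(\eta',\omega^{\tau_k})$ is the pair $(\eta,\omega)$ shifted down by $j$. By vertical covariance, the term of \eqref{eq:sum1} at $(u,z+j)$ equals the term of \eqref{eq:sum2} at $(u,z)$.

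Suppose now that $\dist(u,S)\leq2L_k$ and that $x=(u,z)\notin T^{+L_{2k}}$. Every $y\in B(x,L_k)$ satisfies
\[
\dist(y,T)>L_k^2-L_k>3KL_k\geq K\dist(\pi y,S).
\]
By (D), $\eta=s$ is constant on this ball. The ball contains the $k$-tile of $x$, so the constant is $s_x^k$, and the term of \eqref{eq:sum1} at $x$ vanishes. Since $S\times\{0\}\subset T$, we also have $|z|>L_{2k}$. By (C), $\eta'\equiv\rho_x$ on $B(x,r_k)$, and the term of \eqref{eq:sum2} at $x$ vanishes too.

So only terms with $x\in T^{+L_{2k}}$ contribute to the difference of the two sums. Outside $\cB_n^0$, this difference is at most $4n/r_k$ in absolute value. With (A), we get
\[
\cH(\eta)\geq\cH_{k_0}(\eta')+2n-\sum_{k\geq k_0}\frac{4n}{r_k}.
\]
By (B) and Proposition \ref{prop:coarse}(b), $P_j\subset S^{+L_{j+1}}$ for all $j$. Hence (C) gives $\eta'\in\cR_{k_0}$. The map $\eta\mapsto\eta'$ is injective on $\cA(n,E,T)$, by (A). Writing $\mathcal Z_\ell=\sum_{\zeta\in\cR_\ell}e^{-\beta\cH_\ell(\zeta)}$, we obtain
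\begin{equation}\label{eq:step1}
\sum_{\eta\in\cA(n,E,T)}e^{-\beta\cH(\eta)}\leq\exp\Big(-2\beta n+\sum_{k\geq k_0}\frac{4\beta n}{r_k}\Big)\mathcal Z_{k_0}.
\end{equation}

\medskip
\textit{Undoing the shift.} We show that
\begin{equation}\label{eq:step2}
\mathcal Z_\ell\leq e^{5\beta n/r_\ell}\mathcal Z_{\ell+1}\qquad\text{for all }\ell\geq k_0.
\end{equation}
If $P_\ell=\emptyset$, then $\cH_\ell=\cH_{\ell+1}$ and there is nothing to prove. Otherwise, let $\zeta\in\cR_\ell$ and consider a dropped term, with $k>\ell$ and $x=(u,z)$. It has $\dist(u,S)\leq r_k+L_{\ell+1}\leq2L_k$. If $x\notin T^{+L_{2k}}$, then $|z|>L_{2k}$ as before. By \eqref{eq:Rl}, $\zeta\equiv\rho_x$ on $B(x,r_k)$, so the term vanishes. Hence, outside $\cB_n^0$,
\[
|\cH_i(\zeta)-\cH_{\ell,i}(\zeta)|\leq\sum_{k>\ell}\frac{2n}{r_k}=\frac n{r_\ell},\qquad i\in\{\ell,\ell+1\}.
\]
Outside $\cB_n^0\cup\cB_n^1$ we then have
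\[
\mathcal Z_\ell\leq e^{\beta n/r_\ell-\beta F_{\ell,\ell}}\leq e^{4\beta n/r_\ell-\beta F_{\ell,\ell+1}}\leq e^{5\beta n/r_\ell}\sum_{\zeta\in\cR_\ell}e^{-\beta\cH_{\ell+1}(\zeta)},
\]
and \eqref{eq:step2} follows from $\cR_\ell\subset\cR_{\ell+1}$.

For large $\ell$ we have $\mathcal Z_\ell=\mathcal Z$. Since $\sum_{k\geq3}9/r_k\leq1$, inequalities \eqref{eq:step1} and \eqref{eq:step2} and Lemma \ref{lem:potential}(c) prove \eqref{eq:peierls}.

\medskip
\textit{Summing over contours.} By \eqref{eq:peierls} and Propositions \ref{prop:bad} and \ref{prop:entropy}, after increasing $\beta_0$,
\begin{equation}\label{eq:AR}
\E\,\mu_\Lambda(I(\sigma)\in\cA_R)\leq\sum_{n\geq cR^{1/a}}\big(e^{(C-\beta)n}+\delta e^{-cn^{\kappa/(2a)}}\big)\leq C\delta e^{-cR^\theta}.
\end{equation}
The box $\Lambda$ is arbitrary, so we may translate $u$ to the origin. The choice $R=|z|+1$ gives the first bound.

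For the other two, write $\eta=I(\sigma)$. The set $\{\sigma\neq\rho\}$ is covered by the three sets
\[
\{\eta\neq\rho\},\qquad V_\infty^+(\eta)\cap\{\sigma=-1\},\qquad V_\infty^-(\eta)\cap\{\sigma=+1\}.
\]
On $\cD_R$, one of them is $R$-dense. Given $\eta$, each of the last two is $R$-dense with probability at most $q_R$. This holds in $\Lambda_N$ by the definition of $q_R$, and passes to the limit because all the events are local. In the same way, they contain $x$ with probability at most $q_1$, centered at $x$. We conclude by \eqref{eq:AR} and Proposition \ref{prop:bulk}, increasing $\beta_0$ and decreasing $\varepsilon_0$ if needed.
\end{proof}

\begin{proof}[Proof of the main theorem]
By vertical translation, it is enough to construct $\mu^0$. Suppose that $\Lambda$ and $\Lambda'$ contain $[-2R,2R]^d$. A disagreement cluster that meets $B(0,R)$ and leaves $B(0,2R)$ contains an $R$-path. One of the two configurations differs from $\rho$ on at least half of it. By \eqref{eq:swap},
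\[
\E\|\mu_\Lambda-\mu_{\Lambda'}\|_{B(0,R)}\leq\E\mu_\Lambda(\cD_R)+\E\mu_{\Lambda'}(\cD_R)\leq2\delta e^{-cR^\theta}.
\]
For $\Lambda=[-N,N]^d$, $\Lambda'=[-N-1,N+1]^d$ and $R=\lfloor N/2\rfloor$, this is summable in $N$. So the measures converge almost surely to a Gibbs measure $\mu^0$, which inherits the last two bounds of Theorem \ref{thm:rigid}.

Let $\Omega^j$ be the set of configurations that differ from $\operatorname{sign}(x_D-j-\frac12)$ with upper density at most $3/8$ along every infinite path. These sets are invariant under horizontal translations. They are disjoint, as one sees along a horizontal half-line. A configuration that lies in only finitely many $\cD_R$ belongs to $\Omega^0$. So, by the Borel--Cantelli lemma, $\mu^j$ is almost surely concentrated on $\Omega^j$. This proves mutual singularity.

Two configurations of $\Omega^0$ cannot disagree along an infinite path. By \eqref{eq:swap}, $\mu^0$ is therefore the \emph{only} Gibbs measure concentrated on $\Omega^0$. Any Gibbs measure that appears in a convex decomposition of $\mu^0$ is concentrated on $\Omega^0$, so $\mu^0$ is extremal. A horizontal translate of $\mu^0$ is a Gibbs measure for the translated disorder and is concentrated on $\Omega^0$, which gives covariance.

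Finally, let $X=\sum_{R\geq1}\mathbf 1_{\cD_R}$, a lower semicontinuous function of $\sigma$. The expectation $\E\mu^0(X)$ is bounded uniformly in $\beta\geq\beta_0$. By Fatou's lemma, there is almost surely a sequence of integers $\beta\to\infty$ along which $\mu^0(X)$ stays bounded. Any weak limit point $\nu$ along this sequence has $\nu(X)<\infty$. If a local modification lowers the energy of a local pattern by $b>0$, the pattern has probability at most $e^{-\beta b}$. So $\nu$ is concentrated on ground configurations. Thus $\Omega^0$, and likewise each of the disjoint sets $\Omega^j$, almost surely contains a ground configuration.
\end{proof}

\section{Concluding Remarks}

We proved that Dobrushin states survive weak disorder in the couplings and in the field when $D\geq4$. The dimension enters in the comparison between the entropy of the approximations at scale $L$, which is at most of order $nL^{-2}\log L$ when $d\geq3$, and the concentration exponent $nL^{-3/2}$. For $D=3$ the interface is expected to be rough \cite{HH,BoK2}, so the range of dimensions should be optimal.

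We did not optimize the constants. In the zero-temperature setting of \cite{BGP}, that paper gives a much better exponent for the tail of the height, as well as an explicit dependence of the admissible disorder on the dimension.

Hypothesis (H2) is used only at the end of the proof of Proposition \ref{prop:bulk}, to make the estimate uniform in the domain. Proving that proposition for frustrated couplings together with a random field would remove it. Our method does not address strong bond disorder, for which rigidity is still predicted in high dimensions, see \cite{BGP} and the references there.

\end{document}
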